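\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\be}{\mathbf e}
\newcommand{\sV}{\mathsf V}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Coulomb particle systems with prescribed mean field limit}
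\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Newton's equations for $N$ point particles on the three-dimensional torus, with the exact Coulomb or gravitational force in the mean field scaling and no independence assumption on the initial data. We determine all smooth limits which depend on one space variable. On any finite time interval, such a density is a limit of exact trajectories, with convergence of the energy, if and only if it obeys the local conservation laws of mass, momentum and energy. In particular the deterministic mean field limit to the Vlasov--Poisson equation is false, and the same particle system also converges to solutions of the Vlasov--Poisson--Boltzmann, Vlasov--Poisson--Landau and Euler--Poisson equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this work is the particle system
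\begin{equation}\label{eq:newton}
\dot X^i=V^i,\qquad \dot V^i=\frac{\sigma}{N}\sum_{j\ne i}K(X^i-X^j),\qquad i=1,\dots,N,
\end{equation}
on $\TT^3\times\RR^3$. Here $K=-\nabla G$, where $G$ is the zero-mean solution of $-\Delta G=\delta_0-1$. The sign $\sigma=1$ gives the electrostatic force and $\sigma=-1$ the gravitational one. There is no cut-off, no noise and no external force. The empirical measure $\mu^N_t=\frac1N\sum_i\delta_{(X^i_t,V^i_t)}$ is expected to approach a solution of the Vlasov--Poisson equation $Q[f]=0$, where
\begin{equation}\label{eq:Q}
Q[f]:=\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf,\qquad E=\sigma K*\rho,\qquad \rho=\int f\dd v.
\end{equation}

This expectation can be made precise in two ways, both described in the introduction of \cite{HJ}. In the probabilistic problem the initial data are independent with law $f_0$. In the deterministic problem they are only required to satisfy $\mu^N_0\to f_0$, and one asks whether $\mu^N_t\to f_t$.

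For Lipschitz forces the deterministic statement is due to Braun--Hepp \cite{BH} and Dobrushin \cite{Dob}. An argument of Tanaka \cite{Tan}, taken up in \cite{CDFM}, extends it to systems with arbitrary continuous additive inputs. Our starting point is the paper \cite{GHM} by Galeati, Harang and Mayorcas, who carry this theory beyond the Lipschitz class, up to convolution kernels in $W^{1,q}$ with $q>d$. They show that a solution with an $L^p$ density is stable against every other solution. Since empirical measures are solutions too, convergence follows along any converging sequence of inputs. We ask how much of this principle survives for the force which motivates the subject.

For singular Newtonian systems, deterministic results are known in dimension one \cite{Hau}, for forces of size $|x|^{-\alpha}$ with $\alpha<1$ under quantitative conditions on the data \cite{HJ}, and for the repulsive Coulomb force when the limit is monokinetic and the energy converges \cite[Appendix]{Ser}. The probabilistic problem has recently been solved for square-integrable forces \cite{BDJ}, for the two-dimensional Coulomb force \cite{DJ}, and for all sub-Coulomb forces in three dimensions in the presence of vanishing noise \cite{NN}. It has often been remarked that bad data, for instance data leading to clustering, can spoil the limit \cite{Laz,FP}. We know of no result describing what the limit can then be, or proving failure while the energy converges at all times.

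We give a complete answer for densities that depend on one space variable. Fix any $T>0$.

\begin{ass}\label{ass:f}
The function $f\ge0$ is smooth on $[0,T]\times\TT^3\times\RR^3$, each $f_t$ has mass one, and all derivatives of $f$ decay faster than any power of $|v|$.
\end{ass}

We call $f$ \emph{planar} if it depends on $x$ only through $x_1$, and \emph{conservative} if
\begin{equation}\label{eq:cons}
\int_{\RR^3}Q[f]\,(1,v,|v|^2)\dd v=0\qquad\text{on }[0,T]\times\TT^3.
\end{equation}
These are the local conservation laws of mass, momentum and energy.

\begin{defn}\label{def:limit}
The density $f$ is a \emph{particle limit} if, along some sequence $N\to\infty$, there are classical solutions of \eqref{eq:newton} on $[0,T]$ such that
\begin{enumerate}[label=(\alph*)]
\item $\sup_{t\le T}d_4(\mu^N_t,f_t)\to0$, where $d_4$ is the Wasserstein distance of order four;
\item $\lim_{r\to0}\limsup_{N}\sup_{t\le T}\cE^N_r(t)=0$, where
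\[
\cE^N_r(t):=\frac1{N^2}\sum_{i\ne j}\frac{1+|V^i_t|}{|X^i_t-X^j_t|}\,\mathbf 1_{|X^i_t-X^j_t|\le r}.
\]
\end{enumerate}
\end{defn}

Condition (b) forbids hiding energy in close pairs. Together with (a), it makes the kinetic and the potential energy converge separately, uniformly in time.

\begin{thm}\label{thm:main}
Let $\sigma=\pm1$, $T>0$, and let $f$ be planar and satisfy Assumption \ref{ass:f}. Then $f$ is a particle limit if and only if it is conservative.
\end{thm}

Condition \eqref{eq:cons} involves only the velocity moments of $f$ of order at most three. It is therefore very far from determining $f$, and the theorem is a flexibility statement of the kind familiar from fluid mechanics \cite{DLS}. In Section \ref{sec:appl} we deduce that the deterministic mean field limit fails near \emph{every} smooth planar solution of Vlasov--Poisson with compact support, and that chaos in the sense of Kac is not propagated. System \eqref{eq:newton} has the form considered in \cite{GHM}, with inputs constant in time. So the stability principle used there has no Coulomb analogue, even under the extra condition (b).

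The theorem has limits which should be stated plainly. It does not settle the probabilistic problem in three dimensions, which remains open: our initial data are very far from independent. The construction needs $f$ to be planar, produces $N$ only along a subsequence, and gives no rate.

Let us describe the proof. We place the particles on $n$ parallel square lattices of mesh $\eps$, a structure preserved by \eqref{eq:newton}. As $\eps\to0$ the lattices behave like the charged sheets of \cite{Daw}, except that when two of them meet with an offset of order $\eps^2$, all their particles scatter in pairs. This suggests a model of sheets which undergo an arbitrary elastic collision at each meeting, and we show that this model can follow any conservative $f$.

The difficulty is that \eqref{eq:newton} has no control, so all the offsets have to be produced by the initial data. But offsets only matter modulo $\eps$. If the map sending a path of sheets to its offsets is a submersion, then its image contains a ball, hence a point of $\eps\ZZ^{2M}$, where $M$ is the number of meetings. Brouwer's theorem then yields an exact solution. The core of the paper is the proof that this map is generically a submersion, for both signs and all $T$.

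Shadowing chains of collisions by true orbits goes back to Poincar\'e's second species solutions; see Bolotin \cite{Bol} and F\'ejoz--Knauf--Montgomery \cite{FKM}. We also use the quantity $\xi\cdot\dot\xi$ from the theory of dispersing billiards \cite{Sin}, the variation of edge lengths of a metric graph as in \cite{Fri}, and sequences of binary collisions as in Kac's model \cite{Kac}.

The paper is organised as follows. Section \ref{sec:nec} proves that \eqref{eq:cons} is necessary. Section \ref{sec:sheets} introduces the sheet model and establishes the submersion property. Section \ref{sec:shadow} turns paths of sheets into solutions of \eqref{eq:newton}. Section \ref{sec:MFL} steers the sheets, completes the proof and gives applications. Appendix \ref{app} contains two computations on the Coulomb force.

\subsection{Notation and standard facts}\label{sec:notation}
We set $\TT=\RR/\ZZ$, and $|x|$ denotes the distance to the origin on a torus. We write $\be=(1,0,0)$, $\hat u=u/|u|$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. Convergence in $d_4$ is equivalent to weak convergence together with uniform integrability of $|v|^4$.

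Planar densities are identified with densities on $D:=\TT\times\RR^3$, with variables $(s,v)$. Let $k$ be the $1$-periodic function with $k(s)=\frac12-s$ on $(0,1)$ and $k(0)=0$. For planar $\rho$ one has $K*\rho=(k*\rho)\be$, and we then regard $E=\sigma k*\rho$ as a scalar. Thus $|E|\le\frac12$ and $\partial_sE=\sigma(\rho-1)$.

Put $\|g\|_*=\sup\langle v\rangle^8|g|$. The two bounds on $E$ give the classical well-posedness of the planar Vlasov--Poisson equation: a probability density with $\|g_0\|_*<\infty$ launches a unique global solution which is constant along its characteristics, and $\|g_t\|_*$ is locally bounded. Smoothness and compactness of the support are propagated.

\section{Conservation laws under convergence of the energy}\label{sec:nec}

The easy half of Theorem \ref{thm:main} is the computation of Irving and Kirkwood \cite{IK}. It needs no symmetry.

\begin{prop}\label{prop:nec}
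A particle limit satisfying Assumption \ref{ass:f} is conservative.
\end{prop}

\begin{proof}
Let $\varphi\in C^\infty(\TT^3)$. Write $\varphi_i=\varphi(X^i)$, $K_{ij}=K(X^i-X^j)$ and $h_i=\frac12|V^i|^2+\frac\sigma{2N}\sum_{j\ne i}G(X^i-X^j)$. Since $K$ is odd,
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\frac1N\sum_i\varphi_i&=\frac1N\sum_iV^i\cdot\nabla\varphi_i,\\
\frac{\mathrm d}{\mathrm dt}\frac1N\sum_i\varphi_iV^i&=\frac1N\sum_i(V^i\cdot\nabla\varphi_i)V^i+\frac\sigma{2N^2}\sum_{i\ne j}(\varphi_i-\varphi_j)K_{ij},\\
\frac{\mathrm d}{\mathrm dt}\frac1N\sum_i\varphi_ih_i&=\frac1N\sum_i(V^i\cdot\nabla\varphi_i)h_i+\frac\sigma{4N^2}\sum_{i\ne j}(\varphi_i-\varphi_j)K_{ij}\cdot(V^i+V^j).
\end{align*}
The one-particle terms grow at most like $|v|^3$ and converge by (a). The two-particle kernels are continuous off the diagonal and bounded by $C(1+|v|+|v'|)/|x-x'|$, so these terms converge by (a) and (b). Hence the three identities hold, integrated in time, with $f$ in place of $\mu^N$.

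The first two say that $\int Q[f]\dd v=0$ and $\int vQ[f]\dd v=0$. Now differentiate $\int\varphi\,(\frac12|v|^2+\frac\sigma2G*\rho)f$ directly, using \eqref{eq:Q} and the conservation of mass. This gives the third identity with the additional term $\frac12\int\varphi|v|^2Q[f]$, which must therefore vanish.
\end{proof}

\section{Systems of colliding sheets}\label{sec:sheets}

\begin{defn}\label{def:path}
A \emph{regular path} of $n$ sheets on $[a,b]$ is a right-continuous map $t\mapsto(s_i,v_i)_{i\le n}\in D^n$, with continuous positions $s_i$, such that:
\begin{enumerate}
\item positions coincide only at finitely many times $a<t_1<\dots<t_M<b$, called \emph{meetings}, and at time $t_e$ only for one pair $(i_e,j_e)$;
\item between meetings,
\begin{equation}\label{eq:sheets}
\dot s_i=v_{i,1},\qquad\dot v_i=\frac\sigma n\sum_jk(s_i-s_j)\,\be;
\end{equation}
\item at time $t_e$ the sum $v_{i_e}+v_{j_e}$ and the velocities of the other sheets are continuous, while the one-sided limits $u_e^\pm$ of $v_{i_e}-v_{j_e}$ satisfy $|u_e^+|=|u_e^-|$ and $u^\pm_{e,1}\ne0$.
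\end{enumerate}
\end{defn}

We write $\mu_t=\frac1n\sum_i\delta_{(s_i,v_i)}$. A meeting is \emph{trivial} if $u^+_e=u^-_e$. A \emph{leg} is a maximal time interval during which a given sheet has no meeting. Lift the positions to $\RR$. Their mean $\bar s$ moves uniformly, and on each leg
\begin{equation}\label{eq:leg}
\ddot s_i=-\sigma(s_i-\bar s)+c,
\end{equation}
where the constant $c$ depends only on the integer parts of the differences $s_i-s_j$.

The \emph{parameters} of a path are its initial state and the directions $\omega_e=\hat u_e^+\in\mathbb S^2$. Meetings are transversal. By the implicit function theorem, all nearby parameters therefore define regular paths in which the same pairs meet in the same order, and the times and states at the meetings depend smoothly on the parameters. We call these paths \emph{perturbations}. Two observations will be used repeatedly.
\begin{itemize}
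\item Every state of a small perturbation is close to a state of the original path at a nearby time. So if $t\mapsto f_t$ is continuous, a strict bound on $\sup_td_4(\mu_t,f_t)$ survives small perturbations.
\item By time reversal, the final states of the small perturbations fill a neighbourhood of the original final state.
\end{itemize}

\subsection{Existence}
The \emph{collision with normal} $\nu\in\mathbb S^2$ keeps the sum of two velocities and replaces their difference $u$ by $u-2(u\cdot\nu)\nu$. It is a linear isometry of $\RR^6$.

\begin{lem}\label{lem:continue}
Consider a regular path on $[0,a]$, a time $b>a$, and a list of disjoint pairs of sheets, each with a normal. After an arbitrarily small perturbation, the path extends to a regular path on $[0,b]$ with the following rule on $[a,b]$: each listed pair collides with its normal at its first meeting, and all other meetings are trivial.
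\end{lem}

\begin{proof}
By the second observation, it suffices to show that almost every state at time $a$ starts such a path. We use induction on the length of the list.

Suppose the list is empty. Let $\Sigma\subset D^n$ be the set of states in which two different pairs have coinciding positions, or one pair has $s_i=s_j$ and $v_{i,1}=v_{j,1}$. It is a finite union of linear sets of codimension two. The flow with trivial meetings preserves volume and can be continued until the state converges to $\Sigma$, since meetings can accumulate only there.

If this happens before time $b$, then at one of the times $a+l\delta$ the state is within $O(\delta)$ of $\Sigma$. Within a bounded set, such data have measure $O(\delta^{-1}\delta^2)$ for every $\delta$, so they form a null set. So do the data with a meeting at $a$ or $b$.

For a nonempty list, follow this flow until a listed pair first meets, and apply the collision. The new relative velocity has zero first component only for a null set of data. For the other data, the state at any slightly later rational time is a locally diffeomorphic function of the data. Preimages of null sets are thus null, and the induction hypothesis applies from that time on.
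\end{proof}

\subsection{Nondegeneracy}
Write $v_i=(v_{i,1},w_i)$ with $w_i\in\RR^2$, and similarly $u_e^\pm=(u^\pm_{e,1},w_e^\pm)$. For a path on $[0,T]$ we introduce transverse positions and offsets by
\[
y_i(t)=\int_0^tw_i\dd t',\qquad x_i=(s_i,y_i),\qquad J_e=y_{i_e}(t_e)-y_{j_e}(t_e).
\]
Then $J=(J_e)_{e\le M}\in\RR^{2M}$ is a smooth function of the parameters.

\begin{prop}\label{prop:submersion}
Let all legs of a regular path on $[0,T]$ be shorter than $\pi$. Then there are arbitrarily small perturbations at which $J$ is a submersion.
\end{prop}

We first treat a scalar problem, which depends only on the times of the meetings and on the pairs involved. For $T'$ close to $T$, extend or restrict the path to $[0,T']$; this does not change its meetings. We look for continuous functions $\psi_1,\dots,\psi_n$ such that
\begin{equation}\label{eq:scalar}
\begin{cases}
\ddot\psi_i=-\sigma\psi_i\ \text{ on each leg of the sheet }i,\qquad\psi_i(0)=\psi_i(T')=0,\\
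\psi_{i_e}=\psi_{j_e}\ \text{ and }\ \dot\psi_{i_e}+\dot\psi_{j_e}\text{ is continuous at }t_e.
\end{cases}
\end{equation}

\begin{lem}\label{lem:scalar}
There are arbitrarily small perturbations, and times $T'$ arbitrarily close to $T$, for which all $w_e^+\ne0$ and \eqref{eq:scalar} has only the zero solution.
\end{lem}

\begin{proof}
A first perturbation makes all $w_e^+\ne0$. If $\sigma=-1$, integration by parts gives $\sum_i\int(\dot\psi_i^2+\psi_i^2)=0$ and we are done. Let $\sigma=1$.

On a leg of length $\Delta<\pi$, the solution with end values $a,b$ is unique and satisfies
\[
q_\Delta(a,b):=\int(\dot\psi^2-\psi^2)=\frac{(a^2+b^2)\cos\Delta-2ab}{\sin\Delta},\qquad\partial_\Delta q_\Delta(a,b)=-(\dot\psi^2+\psi^2),
\]
the last expression being constant along the leg. Summing over the legs defines a quadratic form in the values $(\psi_e)\in\RR^M$ at the meetings. Its symmetric matrix $H$ depends smoothly on the parameters and on $T'$, and \eqref{eq:scalar} is equivalent to $H\psi=0$.

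In a small open set of parameters and times $T'$, choose a point where $\dim\ker H$ is minimal. Then $H$ has constant rank nearby, so each $\psi\in\ker H$ extends to a smooth section of the kernel. Differentiating $H\psi=0$ gives
\begin{equation}\label{eq:hadamard}
\psi\cdot(\delta H)\psi=0
\end{equation}
for every first-order variation. Suppose that $\psi\ne0$.

Varying $T'$ in \eqref{eq:hadamard} shows that $\psi$ vanishes on all legs ending at $T'$. Let $p$ be the last meeting with $\psi_p\ne0$. Then $\psi$ vanishes on all legs which start after $t_p$. By \eqref{eq:scalar}, at any meeting after $t_p$ the two incoming legs have opposite slopes. Hence $\psi$ vanishes on both of them or on neither, and in the second case both start at or before $t_p$.

Let $i$ and $j$ be the sheets which meet at $p$, with $v_{i,1}>v_{j,1}$ just afterwards. The function $\psi$ is nonzero on both legs leaving $p$, so they end at meetings $e'$ and $e''$ respectively. We have $e'\ne e''$, since otherwise the two legs would arrive with the same nonzero slope.

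We claim that at $e'$ the sheet $i$ meets its partner $l$ from the left. Indeed, neither $i$ nor $l$ has a meeting in $(t_p,t_{e'})$, so no sheet enters or leaves the arc which closes between them. If $l$ came from the left, it would be the left neighbour of $i$ just after $t_p$. Then $l=j$ and $e'=e''$, a contradiction. In the same way, $j$ meets its partner at $e''$ from the right.

Since $w_p^+\ne0$, we can vary $\omega_p$ so that $v_{i,1}$ increases and $v_{j,1}$ decreases, both at unit rate. Keep the other parameters fixed. By \eqref{eq:leg}, only the meetings reached from $p$ by a chain of legs are affected. By the dichotomy above, $e'$ and $e''$ are the only ones among them adjacent to a leg where $\psi\ne0$.

Along the two legs leaving $p$ we have $\delta s_i=\sin(t-t_p)=-\delta s_j$, and the sine is positive because legs are shorter than $\pi$. The partners do not move. The claim therefore gives $\delta t_{e'}<0$ and $\delta t_{e''}<0$. If $\pm\lambda'$ and $\pm\lambda''$ are the nonzero incoming slopes at $e'$ and $e''$, then
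\[
\psi\cdot(\delta H)\psi=-2\lambda'^2\,\delta t_{e'}-2\lambda''^2\,\delta t_{e''}>0.
\]
This contradicts \eqref{eq:hadamard}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:submersion}]
Take the path and the time $T'$ given by Lemma \ref{lem:scalar}. From now on we fix its longitudinal motion $(s_i,v_{i,1})$ and change only the transverse velocities.

\emph{Step 1: linearisation.} With the initial positions fixed, the map $(v(0),\omega)\mapsto(J,x(T'))$ acts between spaces of the same dimension $3n+2M$. It suffices to make its differential injective.

Take a vector in the kernel. Let $\xi_i(t)\in\RR^3$ be the corresponding variation of $x_i(t)$, and let $\theta_e$ be that of $t_e$. With $\bar\xi$ the mean of the $\xi_i$, we have between meetings
\begin{equation}\label{eq:jac1}
\ddot\xi_i=-\sigma(\xi_{i,1}-\bar\xi_1)\be,\qquad\xi(0)=\xi(T')=0.
\end{equation}
At the meeting $e$ put $\zeta=\xi_{i_e}-\xi_{j_e}$. Then
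\begin{equation}\label{eq:jac2}
\begin{cases}
\xi_{i_e}+\xi_{j_e}\text{ and the }\xi_l,\ l\ne i_e,j_e,\text{ are continuous with their derivatives},\\
\zeta^\pm=-\theta_eu_e^\pm,\\
u_e^+\cdot\dot\zeta^+-u_e^-\cdot\dot\zeta^-=-\frac\sigma n\theta_e\big(|u^+_{e,1}|+|u^-_{e,1}|\big).
\end{cases}
\end{equation}
The first line holds because the corresponding velocities and accelerations are continuous. The second says that the relative position at the meeting does not vary, which is the condition $\delta J_e=0$. For the third, note that the relative accelerations at the meeting are $a^\pm=\pm\frac\sigma n\sgn(u^\pm_{e,1})\be$ and that $\delta u_e^\pm=\dot\zeta^\pm+\theta_ea^\pm$, and differentiate $|u_e^+|^2=|u_e^-|^2$.

The system \eqref{eq:jac1}--\eqref{eq:jac2} is square. Its unknowns are $6n$ constants on each of $M+1$ intervals, together with the $\theta_e$. Its equations are $6n$ boundary conditions and $6n+1$ conditions at each meeting. Its determinant $\cD$ is a polynomial in the $w_e^\pm$, with coefficients depending only on the longitudinal motion. If $\cD\ne0$, then $\xi=0$ and $\theta=0$, so that $\delta v(0)=0$ and $\delta\omega=0$.

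The transverse velocities are constant on legs. They are compatible with the longitudinal motion exactly when, at each meeting, $w_{i_e}+w_{j_e}$ is conserved and
\begin{equation}\label{eq:compatible}
w_e^+\cdot w_e^+=w_e^-\cdot w_e^-+d_e,\qquad d_e:=(u^-_{e,1})^2-(u^+_{e,1})^2.
\end{equation}
It remains to find compatible velocities, near the given ones, for which $\cD\ne0$.

\emph{Step 2: large transverse velocities.} Choose distinct $\bar w_i\in\RR^2$ and start from $w_i(0)=A\bar w_i$ with $A$ large. At each meeting keep the direction of the relative transverse velocity, and adjust its length to satisfy \eqref{eq:compatible}. Then $w_i=A\bar w_i+O(1/A)$ on every leg, and $|u_e^\pm|\ge cA$. We claim that $\cD\ne0$ for large $A$.

Let $(\xi,\theta)$ be a nonzero solution. By \eqref{eq:jac2} the Euclidean norm $|\xi|$ is continuous, so $\sup|\xi|^2\le T'\int|\dot\xi|^2$. We may thus normalise $\int|\dot\xi|^2=1$, and then $|\theta_e|=|\zeta^-|/|u_e^-|\le C/A$. Integrating the derivative of $\xi\cdot\dot\xi$, and computing its jumps from \eqref{eq:jac2}, we find
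\begin{equation}\label{eq:virial}
0=\int_0^{T'}\Big(|\dot\xi|^2-\sigma\sum_i(\xi_{i,1}-\bar\xi_1)^2\Big)\dd t+\frac\sigma{2n}\sum_e\theta_e^2\big(|u^+_{e,1}|+|u^-_{e,1}|\big).
\end{equation}
The mean $\bar\xi$ is affine and vanishes at both ends, so $\bar\xi=0$. The first components $\xi_{i,1}$ are bounded in a fixed finite-dimensional space, and $\zeta_1^\pm=O(1/A)$.

If such solutions existed along a sequence $A\to\infty$, every limit of their first components would solve \eqref{eq:scalar} and hence vanish. Then \eqref{eq:virial} would give $0=1$. This proves the claim.

\emph{Step 3: analytic continuation.} Allow complex transverse velocities, with the bilinear dot product in \eqref{eq:compatible}. For $w=(w',w'')\in\CC^2$ put $\alpha=w'+\mathrm iw''$ and $\beta=w'-\mathrm iw''$. Then \eqref{eq:compatible} reads $\alpha_e^+\beta_e^+=\alpha_e^-\beta_e^-+d_e$, which determines $\beta_e^+$ whenever $\alpha_e^+\ne0$. So the compatible velocities with all $\alpha_e^+\ne0$ are parametrised by
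\[
\big(w(0),(\alpha_e^+)_e\big)\in\CC^{2n}\times(\CC\setminus\{0\})^M.
\]
This set is connected and $\cD$ is holomorphic on it. By Step 2, $\cD$ is not identically zero.

The real compatible velocities near the given ones are parametrised by $w(0)$ and by angles $\phi_e$, through $\alpha_e^+=(w_e^-\cdot w_e^-+d_e)^{1/2}\exp(\mathrm i\phi_e)$. This parametrisation extends holomorphically to nearby complex $(w(0),\phi)$. Its differential is triangular with nonzero diagonal, so the extension is an open map. If $\cD$ vanished for all nearby real parameters, it would vanish on a complex open set, and hence everywhere. This is impossible.
\end{proof}

\section{Coulomb systems with periodic structure}\label{sec:shadow}

For an integer $m$ let $\eps=1/m$ and
\[
\Gamma_\eps=\{0\}\times(\eps\ZZ/\ZZ)^2\subset\TT^3,\qquad K_\eps(x)=\eps^2\sum_{\gamma\in\Gamma_\eps}K(x+\gamma).
\]
Since $K$ is odd, $\sum_{\gamma\ne0}K(\gamma)=0$. Therefore the $N=nm^2$ points $x_i+\gamma$, with $i\le n$ and $\gamma\in\Gamma_\eps$, solve \eqref{eq:newton} as soon as
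\begin{equation}\label{eq:reduced}
\ddot x_i=\frac\sigma n\sum_{j\ne i}K_\eps(x_i-x_j).
\end{equation}

\begin{prop}\label{prop:shadow}
Consider a regular path on $[0,T]$ whose legs are shorter than $\pi$. Let $\sV=1+\sup_{i,t}|v_i(t)|$ and $\delta>0$. For all large $m$ there is a classical solution of \eqref{eq:newton} on $[0,T]$, with $N=nm^2$, such that for every $t$ and $r$,
\begin{align}
d_4(\mu^N_t,\mu_{t'}\otimes\mathrm dy)&\le\delta+C\sV n^{-1/4}\quad\text{for some $t'$ with }|t-t'|\le\delta,\label{eq:sh1}\\
\cE^N_r(t)&\le C(r+\delta)\int(1+|v|)\dd\mu^N_t+C\sV^3/n.\label{eq:sh2}
\end{align}
Here $\mathrm dy$ is the Lebesgue measure on $\TT^2$ and $C$ is universal.
\end{prop}

\begin{proof}
\emph{Step 1: preparation.} Exchanging the labels of two sheets after they meet replaces $u_e^+$ by $-u_e^+$, and changes neither $\mu_t$ nor the lengths of the legs. So we may assume $u_e^+\cdot u_e^-\ge0$. By Proposition \ref{prop:submersion} and one more small perturbation, we may then assume that $J$ is a submersion and that
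\[
\omega_e\ne\hat u_e^-,\qquad\omega_e\cdot\hat u_e^->-\tfrac12\qquad\text{for all }e.
\]
Hence there is a closed ball $B\subset\RR^{2M}$, of arbitrarily small radius $\varrho$, and a continuous family of perturbations $P(z)$, $z\in B$, with $J(P(z))=z$. We take $\varrho$ so small that there are fixed times $0=\hat t_1<\dots<\hat t_{M+1}=T$ with $\hat t_e<t_e<\hat t_{e+1}$ for all these paths.

\emph{Step 2: an auxiliary dynamics.} Fix a large $R$. Starting from the initial state of $P(z)$, with $y_i(0)=0$, solve
\begin{equation}\label{eq:hybrid}
\ddot x_i=\frac\sigma n\sum_{j\ne i}K_\eps(x_i-x_j-c_{ij}),\qquad x_i\in\TT\times\RR^2.
\end{equation}
The shifts $c_{ij}=-c_{ji}\in\{0\}\times\RR^2$ are initially zero and are updated as follows.

Let $t_e'$ be the first time after $\hat t_e$ at which $|s_{i_e}-s_{j_e}|=R\eps^2$, and let $u$ be the relative velocity of the pair at that time. Let $X_R(u,\omega_e)$ be the vector given by Lemma \ref{lem:kepler} with $\lambda=\sigma/(2\pi n)$. At time $t_e'$ we redefine
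\[
c_{i_ej_e}:=x_{i_e}-x_{j_e}-\eps^2X_R(u,\omega_e)=:\big(0,J_e^{\eps,R}(z)\big).
\]
Positions and velocities are left unchanged. If all the $J_e^{\eps,R}(z)$ lie in $\eps\ZZ^2$, the shifts have no effect, and we have a solution of \eqref{eq:reduced}.

\emph{Step 3: comparison with the sheets.} Write $o(1)$ for a quantity which tends to zero, uniformly in $z\in B$, when first $\eps\to0$ and then $R\to\infty$. We show by induction on $e$ that the solution of \eqref{eq:hybrid} exists up to time $\hat t_{e+1}$, depends continuously on $z$, and is then within $o(1)$ of the state of $P(z)$.

On $[\hat t_e,\hat t_{e+1}]$ all pairs other than $(i_e,j_e)$ remain separated in the first coordinate. By \eqref{eq:K1}, they interact through the smooth sheet force up to $O(\eps^2)$, whatever the shifts. Let $s=s_{i_e}-s_{j_e}$. We distinguish three phases.

\emph{Approach.} Away from $t_e$, the force of the pair is also the sheet force up to $O(\eps^2)$. Near $t_e$ we have $|\dot s|\ge c>0$ along $P(z)$. As long as $|\dot s|\ge c/2$ and $|s|\ge R\eps^2$, the total impulse of the error in \eqref{eq:K1} is at most
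\[
C\int_{R\eps^2}^\infty\frac{\eps^2}{s^2}\dd s=\frac CR.
\]
Gr\"onwall's lemma and a continuity argument show that $t_e'=t_e+o(1)$, and that the state at time $t_e'$ is within $o(1)$ of the incoming state of $P(z)$. The level $|s|=R\eps^2$ is reached transversally, so $t'_e$ and $J_e^{\eps,R}$ are continuous in $z$. Moreover
\begin{equation}\label{eq:Jclose}
J_e^{\eps,R}(z)=z_e+o(1).
\end{equation}

\emph{Scattering.} Put $X(\tau)=\eps^{-2}(x_{i_e}-x_{j_e}-c_{i_ej_e})(t_e'+\eps^2\tau)$. Then $X(0)=X_R(u,\omega_e)$ and $X'(0)=u$. By \eqref{eq:K2}, as long as $X$ is bounded,
\[
X''=\lambda\frac X{|X|^3}+O\big(\eps^2\log(2/\eps)\big).
\]
For fixed $R$ and $\eps\to0$, the function $X$ thus approaches in $C^1[0,\tau_R]$ the solution described in Lemma \ref{lem:kepler}. This phase lasts a time $\eps^2\tau_R=o(1)$. During it, the positions, the sum $v_{i_e}+v_{j_e}$ and the other velocities change by $o(1)$, and
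\begin{equation}\label{eq:inner}
|v_{i_e}|+|v_{j_e}|\le C\sV,\qquad|X|^{-1}\le Cn\sV^2,
\end{equation}
with $C$ universal. At its end $|s|\ge R\eps^2$, the distance $|s|$ is increasing, and the relative velocity is $u_e^++o(1)$.

\emph{Departure.} Since $u^+_{e,1}\ne0$, the estimate used for the approach applies again, up to time $\hat t_{e+1}$. This closes the induction.

\emph{Step 4: removing the shifts.} By \eqref{eq:Jclose}, for large $R$ and all small $\eps$, the continuous map $J^{\eps,R}:B\to\RR^{2M}$ is within $\varrho/2$ of the identity. For $z_0$ in the concentric ball of radius $\varrho/2$, the map $z\mapsto z_0+z-J^{\eps,R}(z)$ sends $B$ to itself. By Brouwer's theorem it has a fixed point, at which $J^{\eps,R}(z)=z_0$. For small $\eps$ we can take $z_0\in\eps\ZZ^{2M}$. We obtain a solution of \eqref{eq:reduced}, and hence of \eqref{eq:newton}.

\emph{Step 5: estimates.} The measure $\mu^N_t$ is within $\eps$ of $\frac1n\sum_i\delta_{(s_i,v_i)}\otimes\mathrm dy$. By Step 3, the state $(s_i,v_i)_i$ is within $o(1)$ of a state of $P(z)$ at a time $t+o(1)$. The only exception concerns the two velocities involved in a scattering phase, which satisfy \eqref{eq:inner}. This gives \eqref{eq:sh1}.

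For \eqref{eq:sh2}, comparison with an integral gives
\[
\eps^2\sum_{\gamma\in\Gamma_\eps}\frac{\mathbf 1_{|x+\gamma|\le r}}{|x+\gamma|}\le C(r+\eps)+\frac{\eps^2}{\dist(x,\Gamma_\eps)}.
\]
For $x=0$, the sum over $\gamma\ne0$ is bounded by the first term alone. For $x=x_i-x_j$ the last term is at most $1/R$, unless the pair is in a scattering phase. In that case it is at most $Cn\sV^2$, by \eqref{eq:inner}. Multiply by $n^{-2}(1+|v_i|)$ and sum over $i,j$.
\end{proof}

\section{Mean Field Convergence}\label{sec:MFL}

It remains to steer the sheets. In this section we consider sequences of regular paths with $n\to\infty$. Each use of Lemma \ref{lem:continue} perturbs the part of the path already built. We always take this perturbation so small that it affects the estimates by at most $1/n$.

\subsection{Abstract criteria}
Without collisions the sheets follow the Vlasov--Poisson equation. This is the stability estimate of Hauray \cite{Hau}, whose short proof we recall.

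\begin{lem}\label{lem:transport}
Let $g$ be a planar solution of Vlasov--Poisson on $[a,b]$ with $\sup_t\|g_t\|_*<\infty$. Consider regular paths on $[a_n,b]\subset[a,b]$ with only trivial meetings. If $d_4(\mu_{a_n},g_{a_n})\to0$, then $\sup_{t\in[a_n,b]}d_4(\mu_t,g_t)\to0$.
\end{lem}

\begin{proof}
Couple a random sheet $(S,V)$ and a characteristic $(\bar S,\bar V)$ optimally at time $a_n$, and put $\Delta=|S-\bar S|+|V-\bar V|$. Primes denote an independent copy. For real $x,\bar x$,
\[
|k(x)-k(\bar x)|\le|x-\bar x|+\mathbf 1_{\dist(\bar x,\ZZ)\le|x-\bar x|}.
\]
Take $x=S-S'$ and $\bar x=\bar S-\bar S'$. The indicator is at most $\mathbf 1_{\dist(\bar x,\ZZ)\le2\Delta}+\mathbf 1_{\dist(\bar x,\ZZ)\le2\Delta'}$. Since $\bar S$ has a bounded density, this has expectation at most $C\EE\Delta$. Gr\"onwall's lemma gives $\EE\Delta_t\le C\EE\Delta_{a_n}$. The accelerations are bounded, so $\Delta_t\le C(1+\Delta_{a_n})$, and therefore $\EE\Delta_t^4\le C(\EE\Delta_t+\EE\Delta_{a_n}^4)$.
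\end{proof}

We next show that collisions can change the local velocity distribution at will. Fix a countable dense set of normals. A \emph{word} is a finite sequence of collisions, with normals from this set, between specified entries of a tuple in $(\RR^3)^p$. It acts as a linear isometry.

\begin{lem}\label{lem:words}
Let $p\ge3$, and let $V,W\in(\RR^3)^p$ have the same total momentum and energy. Suppose that no three entries of $W$ are collinear. Then $W$ is a limit of images of $V$ under words.
\end{lem}

\begin{proof}
The closure of the set of these images is compact and invariant under all collisions. Let $U$ maximise $\sum_aU_a\cdot W_a$ over it. A collision can give $U_a-U_b$ any direction, so $U_a-U_b=\lambda_{ab}(W_a-W_b)$ with $\lambda_{ab}\ge0$. Summing around a triangle, which is nondegenerate, gives $\lambda_{ab}=\lambda_{bc}=\lambda_{ac}$. Hence all the $\lambda_{ab}$ are equal. Equality of momenta and energies then forces $U=W$.
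\end{proof}

\begin{prop}\label{prop:rearrange}
Let $g,h$ be probability densities on $D$ with finite fourth moments, such that $\int(g-h)(1,v,|v|^2)\dd v=0$ for almost every $s$. Consider regular paths on $[0,a_n]$ with $d_4(\mu_{a_n},g)\to0$. After small perturbations, they extend to regular paths on $[0,b_n]$, with $b_n-a_n\to0$, such that
\[
d_4(\mu_{b_n},h)\to0,\qquad\limsup_n\sup_{t\in[a_n,b_n]}d_4(\mu_t,g)\le d_4(g,h).
\]
Moreover the sheets $1$ and $2$ are never listed for a collision in Lemma \ref{lem:continue}.
\end{prop}

\begin{proof}
By a diagonal argument, it suffices to obtain both conclusions up to an arbitrarily small fixed error. Let $\delta>0$.

\emph{Step 1: finitely many types.} Let $S$ be distributed according to the common spatial density of $g$ and $h$. Given $S$, let $V_1,\dots,V_p$ and $W_1,\dots,W_p$ be independent, with the conditional laws of $v$ under $g$ and $h$ respectively. Let $\bar V,\bar W$ be the empirical means and $\Theta_V,\Theta_W$ the empirical variances. Set
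\[
W_a'=\bar V+(\Theta_V/\Theta_W)^{1/2}(W_a-\bar W).
\]
Then $W'$ has the same momentum and energy as $V$, and almost surely no three of its entries are collinear. By the law of large numbers, we can fix $p$ so that
\begin{equation}\label{eq:LLN}
\frac1p\sum_a|W_a'-W_a|^4\le\delta^4
\end{equation}
with probability at least $1-\delta$.

A \emph{type} is a triple $(\mathsf w,U,r)$, made of a word $\mathsf w$ of length $\ell$, a rational tuple $U$ and a rational $r>0$, with two properties. First, $2^\ell r\le\delta$. Second, when $\mathsf w$ is applied to $U$, the first components of the two incoming velocities differ by more than $2^{\ell+2}r$ at each collision.

For a given word, the tuples for which one of these differences vanishes lie in finitely many hyperplanes. Since $V$ has a density, Lemma \ref{lem:words} shows that almost surely some type satisfies
\begin{equation}\label{eq:type}
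\max_a|V_a-U_a|<r,\qquad\max_a|(\mathsf wU)_a-W_a'|<\delta.
\end{equation}
There are countably many types. So we can find finitely many disjoint events $\Omega_\alpha$, of total probability at least $1-2\delta$, on each of which \eqref{eq:LLN} holds and \eqref{eq:type} holds for a fixed type $(\mathsf w_\alpha,U_\alpha,r_\alpha)$. Put
\[
g_{\alpha,a}=\tfrac1p\,\PP\big(\Omega_\alpha,\ (S,V_a)\in\cdot\,\big),\qquad g_*=g-\sum_{\alpha,a}g_{\alpha,a}\ge0.
\]
The spatial marginal of $g_{\alpha,a}$ has a density $\rho_\alpha\in L^1(\TT)$ which does not depend on $a$. Define
\[
\tilde h=g_*+\sum_{\alpha,a}\rho_\alpha(s)\dd s\otimes\delta_{(\mathsf w_\alpha U_\alpha)_a}.
\]
The construction couples $\tilde h$ with $h$. On the union of the $\Omega_\alpha$ this coupling costs at most $2\delta$ in $d_4$. On the complement its cost tends to zero with $\delta$, uniformly in $p$, because the laws of $V_a$ and $W_a$ are fixed and have fourth moments. Thus $d_4(\tilde h,h)\to0$ as $\delta\to0$.

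\emph{Step 2: classes of sheets.} Fix a large integer $q$. Split the sheets into a class $*$, containing the sheets $1$ and $2$, and classes $(\alpha,a,l)$ with $l\le q$. We require the empirical measures of the classes, with weights $1/n$, to converge weakly to $g_*$ and $g_{\alpha,a}/q$ respectively. To achieve this, share out the sheets in each cell of a partition of $D$ in the appropriate proportions, and refine the partition slowly as $n\to\infty$.

We work in $q$ rounds. In round $l$ we treat the indices $\alpha$ one after another, and perform the collisions of $\mathsf w_\alpha$ in order between the classes $(\alpha,a,l)$. Each of these finitely many operations will take a time $o(1)$ and will discard $o(n)$ sheets, which are not listed again. Accelerations are bounded by $\frac12$, so apart from the collisions all velocities change by $o(1)$. In particular the spatial marginals of the classes keep their limits $\rho_\alpha/q$.

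Before starting on $\mathsf w_\alpha$, we discard the $o(n)$ sheets of class $(\alpha,a,l)$ whose velocity is not within $r_\alpha$ of $(U_\alpha)_a$. We maintain the following property: after $j$ collisions of the word, the remaining velocities are within $2^jr_\alpha$ of the corresponding entries of the image of $U_\alpha$.

\emph{Step 3: one collision of the word.} By the definition of a type, one of the two classes concerned is faster than the other in the first coordinate, by at least some fixed $\gamma>0$. Cut $\TT$ into intervals of length $\kappa$. Pair as many as possible of the fast sheets in each interval with slow sheets in the next interval to the right, and discard the rest.

As $n\to\infty$, the discarded fraction is asymptotically at most $\|\rho_\alpha-\rho_\alpha(\cdot+\kappa)\|_{L^1}$. It is therefore $o(1)$ if $\kappa=\kappa_n\to0$ slowly. Apply Lemma \ref{lem:continue} to these pairs, with the normal prescribed by the word, for a time $5\kappa_n/\gamma$. For large $n$ every pair meets during this time, and collides. A collision is an isometry of $\RR^6$, so it multiplies the bound on the velocity errors by at most $\sqrt2<2$. The property is maintained.

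\emph{Step 4: conclusion.} Every sheet which is ever listed has velocity bounded by a constant $C_\delta$, independent of $q$ and $n$. After $l$ rounds, the empirical measure is within $\delta+o(1)$ of $(1-l/q)g+(l/q)\tilde h$. This measure is within $d_4(g,\tilde h)$ of $g$, and it equals $\tilde h$ for $l=q$. During a round, only a fraction $1/q+o(1)$ of the sheets collide, which causes a further error of at most $2C_\delta q^{-1/4}+o(1)$. Choose $\delta$ small and then $q$ large.
\end{proof}

\subsection{Applications to particular limits}\label{sec:appl}
We now approximate a conservative density by pieces of Vlasov--Poisson solutions, separated by jumps to which Proposition \ref{prop:rearrange} applies.

\begin{lem}\label{lem:splitting}
Let $f$ be planar and conservative, satisfy Assumption \ref{ass:f}, and let $\eta>0$. There are times $0=\tau_0<\dots<\tau_L=T$ and probability densities $g_t$, with a prescribed left limit $g_{0^-}$, such that:
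\begin{enumerate}[label=\roman*.]
\item $g$ solves Vlasov--Poisson on each $[\tau_l,\tau_{l+1})$, and $\|g_t\|_*$ is bounded;
\item $g_{\tau_l^-}$ and $g_{\tau_l}$ have the same local mass, momentum and energy;
\item $d_4(g_t,f_t)\le\eta$ for all $t$, and the same holds for the left limits.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: a positive approximation.} Let $\Phi(t,s)$ be the zero-mean periodic primitive of $E$ in $s$. Choose $\chi\in C_c^\infty(\RR^3)$, even in each variable, with $\int\chi=\int|v|^2\chi=0$ and $\int v_1^2\chi=1$. For $A>0$, let $h_A$ be the probability density proportional to $\langle v/A\rangle^{-8}$, and set
\[
H(t,s,v)=h_A(v)+\Phi(t,s)A^{-5}\chi(v/A).
\]
We fix $A$ so large that $H\ge h_A/2$. The density $H$ has local mass one, zero momentum, constant energy, zero energy flux, and $\partial_s\int v_1v\,H\dd v=E\be$. Hence $Q_H:=\partial_tH+v_1\partial_sH+E\partial_{v_1}H$ is orthogonal to $1$, $v$ and $|v|^2$.

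For $\beta>0$ put $c=(1+\beta)^{-1/2}$ and
\[
f^\beta(t,s,v)=c^{-1}(f+\beta H)(ct,s,v/c).
\]
This is a probability density with field $c^2E(ct,s)$, and $Q[f^\beta]=(Q[f]+\beta Q_H)(ct,s,v/c)$. So $f^\beta$ is conservative, and it converges to $f$ in $d_4$, uniformly in time, as $\beta\to0$. Replacing $f$ by $f^\beta$ and writing $Q=Q[f]$, we may therefore assume
\[
f\ge c_0\langle v\rangle^{-8},\qquad f+|\partial_{v_1}f|+|Q|+|\partial_tQ|+|v_1\partial_sQ|+|\partial_{v_1}Q|\le C\langle v\rangle^{-8}.
\]

\emph{Step 2: splitting.} Let $\tau=T/L$ and $\tau_l=l\tau$. Start from $g_{0^-}=f_0$, set $g_{\tau_l}=g_{\tau_l^-}+\tau Q_{\tau_l}$, and solve Vlasov--Poisson on $[\tau_l,\tau_{l+1})$. This is legitimate as long as $g_{\tau_l}\ge0$, and ii.\ follows from \eqref{eq:cons}. On that interval put
\[
r=g-f-(\tau_{l+1}-t)Q_{\tau_l}.
\]
Then $r$ has no jumps and $r_0=0$. Along the characteristics of $g$, its derivative is
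\[
-(E_g-E_f)\partial_{v_1}f-(Q_t-Q_{\tau_l})-(\tau_{l+1}-t)(v_1\partial_s+E_g\partial_{v_1})Q_{\tau_l}.
\]
We have $|E_g|\le\frac12$ and $|E_g-E_f|\le C\|r\|_*$. So the derivative of $\langle v\rangle^8r$ along characteristics is bounded by $C(\|r\|_*+\tau)$. Gr\"onwall's lemma gives $\|g-f\|_*\le C\tau$, with $C$ independent of $\tau$. For small $\tau$ this keeps $g$ positive at every step, and it implies iii.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Necessity is Proposition \ref{prop:nec}. Let $f$ be conservative, fix $\eta>0$, and take $g$ from Lemma \ref{lem:splitting}.

Choose initial states of $n$ sheets, with distinct positions, whose empirical measures converge to $g_{0^-}$ in $d_4$, and with $v_{1,1}=T+3$ and $v_{2,1}=-T-3$. At each time $\tau_l$, $l<L$, use Proposition \ref{prop:rearrange} to pass from $g_{\tau_l^-}$ to $g_{\tau_l}$ in a time $o(1)$. Then continue with trivial meetings up to time $\tau_{l+1}$, using Lemmas \ref{lem:continue} and \ref{lem:transport}. Since $d_4(g_{\tau_l^-},g_{\tau_l})\le2\eta$, we obtain regular paths on $[0,T]$ with
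\[
\limsup_n\sup_{t\le T}d_4(\mu_t,f_t)\le3\eta.
\]
The sheets $1$ and $2$ are never listed, so $v_{1,1}>2$ and $v_{2,1}<-2$ throughout. In any unit of time they meet each other, and every other sheet meets one of them. Hence all legs are shorter than $\pi$.

Letting $\eta\to0$ slowly, we get such paths with $\sup_td_4(\mu_t,f_t)\to0$. Uniform integrability of $|v|^4$ then gives $\sV^4/n\to0$. Apply Proposition \ref{prop:shadow} to each path, with $\delta=1/n$. Estimates \eqref{eq:sh1} and \eqref{eq:sh2} yield (a) and (b) of Definition \ref{def:limit}.
\end{proof}

\begin{cor}\label{cor:fail}
Let $F$ be any smooth planar solution of Vlasov--Poisson with mass one and compact support, and let $T>0$. There is a particle limit $f$ with $f_0=F_0$ and $f_T\ne F_T$.

Moreover, along a sequence $N\to\infty$ there are smooth symmetric initial laws for \eqref{eq:newton} which are $F_0$-chaotic, but whose evolutions at time $T$ are $f_T$-chaotic.
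\end{cor}

\begin{proof}
Choose a nonzero $\chi\in C_c^\infty(\RR^3)$ whose moments of order at most three vanish. Choose a smooth $\varphi(t,s)$ with $\varphi(0,\cdot)=0$ and $\varphi(T,\cdot)\ne0$. We can arrange that $\varphi\chi$ is supported in $\{F>0\}$ and is so small that $f=F+\varphi\chi\ge0$. Then $f$ has the same field as $F$, and
\[
Q[f]=\partial_t\varphi\,\chi+\partial_s\varphi\,v_1\chi+E\varphi\,\partial_{v_1}\chi
\]
satisfies \eqref{eq:cons}. Theorem \ref{thm:main} applies to $f$.

For fixed $N$, the flow of \eqref{eq:newton} is continuous near the trajectory just obtained. Take a smooth symmetric law supported sufficiently close to the permutations of its initial state. The empirical measures then converge to $F_0$ at time $0$ and to $f_T$ at time $T$. This is equivalent to chaos, by \cite[Proposition 2.2]{Szn}.
\end{proof}

\begin{ex}
The following densities are particle limits, for either sign of the force, whenever they are planar and satisfy Assumption \ref{ass:f}.
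\begin{enumerate}[label=\roman*.]
\item Solutions of $Q[f]=\mathcal C(f,f)$, where $\mathcal C$ is a Boltzmann or Landau collision operator. The same is true with $-\mathcal C$ in place of $\mathcal C$, in which case the entropy runs backwards.
\item Local Maxwellians $\rho\,(2\pi\Theta)^{-3/2}\exp(-|v-u|^2/2\Theta)$, where $(\rho,u,\Theta)$ solves the Euler--Poisson system of a monatomic gas with pressure $\rho\Theta$.
\item All spatially homogeneous $f(t,v)$ with constant momentum and energy. For instance, a uniform Maxwellian can split into two beams.
\end{enumerate}
\end{ex}

\appendix
\section{Estimates involving the Coulomb force}\label{app}

\begin{lem}
Let $x=(s,y)$. For a universal constant $C$,
\begin{align}
|K_\eps(x)-k(s)\be|&\le C\eps^2/s^2&&\text{if }0<|s|\le\tfrac12,\label{eq:K1}\\
\Big|K_\eps(x)-\frac{\eps^2x}{4\pi|x|^3}\Big|&\le C\log(2/\eps)&&\text{if }0<|x|\le\eps/4.\label{eq:K2}
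\end{align}
\end{lem}

\begin{proof}
We have $K_\eps=-\nabla G_\eps$, where $-\Delta G_\eps=\delta_0(s)\sum_{\kappa\in\ZZ^2}\exp(2\pi\mathrm i\kappa\cdot y/\eps)-1$. The mode $\kappa=0$ contributes $k(s)\be$ to $K_\eps$. The other modes contribute to $G_\eps$ the terms
\[
\frac\eps{4\pi|\kappa|}\sum_{l\in\ZZ}\exp\Big(\frac{2\pi}{\eps}\big(\mathrm i\kappa\cdot y-|\kappa||s+l|\big)\Big).
\]
Differentiate, and use $\sum_{\kappa\ne0}\exp(-2\pi|\kappa|a)\le Ca^{-2}$ for $a>0$. This gives \eqref{eq:K1}. For \eqref{eq:K2}, note that $K(x)-x/(4\pi|x|^3)$ is bounded near the origin, and that $\eps^2\sum_{\gamma\in\Gamma_\eps\setminus\{0\}}|\gamma|^{-2}\le C\log(2/\eps)$.
\end{proof}

The last lemma is Rutherford's scattering formula, in the form needed in Section \ref{sec:shadow}.

\begin{lem}\label{lem:kepler}
Let $\lambda\ne0$. Let $(u,\omega)$ range over a compact subset of $\RR^3\times\mathbb S^2$ on which $u_1\ne0$, $\omega_1\ne0$, $\omega\ne\hat u$ and $\omega\cdot\hat u\ge-\frac12$. Put
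\[
L=\frac{2\lambda}{|u|}\,\frac{\omega\times\hat u}{|\omega-\hat u|^2},
\]
and let $X_R(u,\omega)$ be the unique vector with first component $-R\sgn u_1$ such that $X_R\times u=L$. For large $R$, the solution of
\[
X''=\lambda X/|X|^3,\qquad X(0)=X_R,\quad X'(0)=u,
\]
is global and satisfies $|\lambda|/|X|\le7|u|^2$ and $|X'|\le4|u|$. Moreover there is a time $\tau_R$ such that, uniformly in $(u,\omega)$,
\[
|X_1(\tau_R)|\ge2R,\qquad X_1(\tau_R)X_1'(\tau_R)>0,\qquad X'(\tau_R)=|u|\omega+O(1/R).
\]
\end{lem}

\begin{proof}
The following quantities are conserved: the angular momentum $X\times X'=L$, the energy $\frac12|X'|^2+\lambda/|X|=\frac12|u|^2+O(1/R)$, and the Runge--Lenz vector
\[
\lambda\hat X-L\times X'=-\lambda\hat u-L\times u+O(1/R).
\]
The bound on $\omega\cdot\hat u$ gives $|L|^2\ge\lambda^2/(3|u|^2)$. Inserting this into
\[
|L|^2/|X|^2\le|X'|^2\le2|u|^2+2|\lambda|/|X|
\]
yields the first two estimates.

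The orbit is a hyperbola. So $X'(\tau)$ and $X(\tau)/\tau$ converge to some $u_\infty$ as $\tau\to\infty$, uniformly in $(u,\omega)$ for fixed $R$. The conservation laws give $|u_\infty|=|u|+O(1/R)$ and
\[
\lambda u_\infty/|u|-L\times u_\infty=-\lambda\hat u-L\times u+O(1/R).
\]
The linear map acting on $u_\infty$ on the left has an inverse of norm at most $|u|/|\lambda|$. By the choice of $L$ we have $|u|\,L\times(\omega-\hat u)=\lambda(\omega+\hat u)$, so $|u|\omega$ solves the same equation with no error term. Hence $u_\infty=|u|\omega+O(1/R)$. Since $\omega_1\ne0$, any sufficiently large $\tau_R$ will do.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bol} S. Bolotin, \emph{Degenerate billiards}, arXiv:1606.06708; \emph{Degenerate billiards in celestial mechanics}, arXiv:1612.08907.
\bibitem{BH} W. Braun and K. Hepp, \emph{The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles}, Comm. Math. Phys. 56 (1977).
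\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions}, arXiv:2402.04695.
\bibitem{CDFM} M. Coghi, J.-D. Deuschel, P. Friz and M. Maurelli, \emph{Pathwise McKean--Vlasov theory with additive noise}, Ann. Appl. Probab. 30 (2020).
\bibitem{Daw} J. Dawson, \emph{One-dimensional plasma model}, Phys. Fluids 5 (1962).
\bibitem{DLS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).
\bibitem{Dob} R. L. Dobrushin, \emph{Vlasov equations}, Funct. Anal. Appl. 13 (1979).
\bibitem{DJ} M. Duerinckx and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions: The 2D Vlasov--Poisson equation and fluctuations}, arXiv:2608.04104.
\bibitem{FP} M. Feistl-Held and P. Pickl, \emph{On the mean-field limit for the Vlasov--Poisson system in two dimensions}, arXiv:2509.17821.
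\bibitem{FKM} J. F\'ejoz, A. Knauf and R. Montgomery, \emph{Lagrangian relations and linear point billiards}, arXiv:1606.01420.
\bibitem{Fri} L. Friedlander, \emph{Genericity of simple eigenvalues for a metric graph}, Israel J. Math. 146 (2005).
\bibitem{GHM} L. Galeati, F. A. Harang and A. Mayorcas, \emph{Distribution dependent SDEs driven by additive continuous noise}, arXiv preprint (2021).
\bibitem{Hau} M. Hauray, \emph{Mean field limit for the one dimensional Vlasov--Poisson equation}, arXiv:1309.2531.
\bibitem{HJ} M. Hauray and P.-E. Jabin, \emph{Particle approximation of Vlasov equations with singular forces: propagation of chaos}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{IK} J. H. Irving and J. G. Kirkwood, \emph{The statistical mechanical theory of transport processes IV}, J. Chem. Phys. 18 (1950).
\bibitem{Kac} M. Kac, \emph{Foundations of kinetic theory}, Proc. Third Berkeley Symp., vol. III (1956).
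\bibitem{Laz} D. Lazarovici, \emph{The Vlasov--Poisson dynamics as the mean field limit of extended charges}, arXiv:1502.07047.
\bibitem{NN} P. T. Nam and T. T. Nguyen, \emph{Propagation of chaos with singular potentials: A weighted duality approach}, arXiv:2611.25687.
\bibitem{Ser} S. Serfaty, \emph{Mean field limit for Coulomb-type flows}, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J. 169 (2020).
\bibitem{Sin} Ya. G. Sinai, \emph{Dynamical systems with elastic reflections}, Russian Math. Surveys 25 (1970).
\bibitem{Szn} A.-S. Sznitman, \emph{Topics in propagation of chaos}, Lecture Notes in Math. 1464, Springer (1991).
\bibitem{Tan} H. Tanaka, \emph{Limit theorems for certain diffusion processes with interaction}, in Stochastic Analysis (Katata/Kyoto, 1982), North-Holland (1984).
\end{thebibliography}

\end{document}
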